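\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Isog}{Isog}
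\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Wr}{Wr}

\title[Isogenies over imaginary quadratic fields]{The Mazur--Kenku theorem for a positive proportion of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a number field $K$, let $\Isog(K)$ be the set of degrees of $K$-rational cyclic isogenies of elliptic curves over $K$. Mazur and Kenku determined $\Isog(\Q)$. Over quadratic fields, the known bounds for this set grow with the field.

We prove unconditionally that
\[
\Isog(K)=\Isog(\Q)=\{1,\dots,19,21,25,27,37,43,67,163\}
\]
for a positive proportion of imaginary quadratic fields $K$, ordered by absolute discriminant.

The proof combines a reciprocity obstruction at the ramified primes with two bounds that are uniform in the level. The first is that $X_0^+(p)$ has $O(p)$ rational points. The second is that, over all the quadratic fields ramified at $7$ together, only $O(1)$ points of $X_0(p)$ fail to lie above a rational point of $X_0^+(p)$.
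\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field. An elliptic curve over $K$ with a $K$-rational cyclic isogeny of degree $N$ exists if and only if the open modular curve $Y_0(N)$ has a $K$-point. Write
\[
\Isog(K)=\{N\geq1:Y_0(N)(K)\neq\varnothing\}.
\]
By the theorems of Mazur \cite{Maz78} and Kenku \cite{Kenku},
\[
\Isog(\Q)=\{1,\dots,19,21,25,27,37,43,67,163\}.
\]
It is a long-standing problem to determine $\Isog(K)$ for other fields. In degree $2$ one expects the following; see \cite{AKMNOV} and \cite[Question~1.1]{BD}.

\begin{conjecture}[Quadratic isogeny conjecture]\label{conj}
For all sufficiently large $N$, every quadratic point on $X_0(N)$ is a cusp or a CM point.
\end{conjecture}

A basic difficulty is that each rational point on $X_0^+(p)=X_0(p)/w_p$ lifts to a point of degree at most $2$ on $X_0(p)$. The Jacobian of $X_0^+(p)$ is not expected to have a quotient of rank $0$, so Mazur's method does not control these points.

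Momose \cite{Momose} proved that $\Isog(K)$ contains finitely many primes for every quadratic field $K$ that is not imaginary of class number one. His bounds, and their refinements by David \cite{David} and Larson--Vaintrob \cite{LV}, grow at least exponentially with the class number and the regulator. Under the generalised Riemann hypothesis (GRH), Banwait \cite{Banwait} determined the primes in $\Isog(K)$ for three quadratic fields, and Banwait, Najman and Padurariu \cite{BNP} determined $\Isog(K)$ for nineteen.

In the other direction, one can fix $N$ and vary $K$. Khawaja and Siksek \cite{KS} and Mocanu and \c Turca\c s \cite{MT} show that various hyperelliptic and bielliptic curves $X_0(N)$ gain no points over $100\%$ of quadratic fields. They do so by restricting the primes that can ramify in the field of a quadratic point. These results treat finitely many levels, whereas $\Isog(K)$ involves all levels at once.

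Very recently, \c Turca\c s \cite{Turcas} deduced a uniform bound for non-CM isogenies in each degree from the weak Bombieri--Lang conjecture. He reports in \cite[\S1.4]{Turcas} that Alp\"oge has announced that conjecture, and such a bound, with the proofs omitted. Any such bound, combined with Section~\ref{sec:small} below, would imply our main theorem. We use neither this announcement nor any conjecture. To our knowledge, no unconditional proof has appeared that $\Isog(K)$ is uniformly bounded on any infinite family of quadratic fields.

\subsection{Our results}
Let $\cF$ be the set of imaginary quadratic fields whose discriminant $D$ satisfies the following conditions.
\begin{enumerate}
\item[(F1)] $D\equiv5\pmod 8$, $D\equiv\pm2\pmod5$, and $3\cdot7\cdot13$ divides $D$.
\item[(F2)] The number of prime factors of $D$ is even.
\item[(F3)] Every prime factor of $D$ is at most $|D|^{1/24}$.
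\end{enumerate}
Fields are always ordered by absolute discriminant.

\begin{theorem}\label{thm:main}
The family $\cF$ has positive lower density among imaginary quadratic fields, and
\[
\Isog(K)=\Isog(\Q)
\]
for $100\%$ of the fields $K\in\cF$.
\end{theorem}

\begin{corollary}\label{cor:main}
For large $X$, there are $\gg X$ quadratic fields $K$ of absolute discriminant at most $X$ for which the primes in $\Isog(K)$ are exactly
\[
2,\ 3,\ 5,\ 7,\ 11,\ 13,\ 17,\ 19,\ 37,\ 43,\ 67,\ 163.
\]
\end{corollary}

We need two counting results for modular curves. The first improves the polynomial bound of Dogra and Le Fourn \cite[\S3.1]{DLF} to a linear one. No larger exponent would suffice for our argument.

\begin{theorem}\label{thm:plus}
For all sufficiently large primes $p$, one has $\#X_0^+(p)(\Q)\ll p$.
\end{theorem}

For a quadratic point $P$, write $P^\sigma$ for its Galois conjugate. Let $u$ be the modular unit $(\eta(\tau)/\eta(p\tau))^{24}$ on $X_0(p)$.

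\begin{theorem}\label{thm:exc}
There is an absolute constant $C$ with the following property. Let $p$ be a sufficiently large prime, and let $\Sigma_p$ be the set of quadratic points $P$ on $Y_0(p)$ such that $7$ ramifies in $\Q(P)$. Then:
\begin{enumerate}
\item at most $C$ points $P\in\Sigma_p$ satisfy $P^\sigma\neq w_pP$;
\item for each $c\in\Q^\times$, at most $C$ points $P\in\Sigma_p$ satisfy $u(P)=c$.
\end{enumerate}
\end{theorem}

We now outline the proof of Theorem~\ref{thm:main}. Consider fields with $|D|\asymp X$. By Theorems~\ref{thm:plus} and~\ref{thm:exc}, the primes $p\leq\sqrt X$ beyond a fixed bound account for $O(X/\log X)$ fields. If $p>\sqrt X$, a point of $Y_0(p)(K)$ forces $-q$ to be a square modulo $p$ for every ramified prime $q$, and this determines the splitting of $p$ in $K$ (Proposition~\ref{prop:dichotomy}). For almost all $K$ the point is then of one of the two kinds counted in Theorem~\ref{thm:exc}, so each such $p$ accounts for $O(1)$ fields. Finally, pigeonhole arguments in the class group give $p=O(X(\log X)^{9/10})$ for almost all $K$. There are only $o(X)$ primes in this range.

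We do not prove Conjecture~\ref{conj}. The argument is ineffective and does not exhibit a particular field.

\subsection{Organisation of the paper}
In Section~\ref{sec:char}, we study the isogeny character of an elliptic curve over a field in $\cF$. Sections~\ref{sec:plus} and~\ref{sec:exc} prove Theorems~\ref{thm:plus} and~\ref{thm:exc} respectively. Section~\ref{sec:count} counts the exceptional fields and ends with the proof of Theorem~\ref{thm:main}.

\section{The isogeny character at ramified primes}\label{sec:char}

In this section, $K$ is a quadratic field, $p\geq5$ is a prime, and $P\in Y_0(p)(K)$. We represent $P$ by an elliptic curve $E/K$ with a Galois-stable subgroup of order $p$, and let $\lambda:G_K\to\FF_p^\times$ be the character giving the action on this subgroup. A bar denotes conjugation in $K$, and $w=w_p$.

\subsection{The isogeny character}
The character $\lambda^{12}$ is unramified away from $p$, so we regard it as a character of the group of fractional ideals prime to $p$. The following facts are standard; see \cite[\S\S5--6]{Maz78}, \cite[Lemma~1]{Momose} and \cite{David}.

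\begin{lemma}\label{lem:char}
\begin{enumerate}
\item Suppose that $p$ is unramified in $K$, and let $\fp\mid p$. There are $r,r'\in\{0,4,6,8,12\}$ such that
\[
\lambda^{12}(\alpha\OO_K)\equiv\alpha^r\bar\alpha^{r'}\pmod\fp
\]
for all $\alpha$ prime to $p$. If $p$ is inert, then $r=r'$. The values $4$ and $8$ occur only if $p\equiv2\pmod3$, and $6$ occurs only if $p\equiv3\pmod4$. If $E$ has potentially multiplicative reduction at $\fp$, then $r\in\{0,12\}$.
\item Let $\fq\nmid p$. If $E$ has potentially multiplicative reduction at $\fq$, then $\lambda^{12}(\fq)=\beta^{12}$ with $\beta\in\{1,\Nm\fq\}$. Otherwise the reduction of $P$ is represented by a pair $(\widetilde E,\widetilde C)$ over $\OO_K/\fq$, and $\lambda^{12}(\fq)=\beta^{12}$, where $\beta\in\FF_p^\times$ is the eigenvalue of Frobenius on $\widetilde C$. In this case
\[
\beta+\Nm\fq/\beta\equiv a\pmod p,\qquad |a|\leq2\sqrt{\Nm\fq},
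\]
where $a\in\Z$ is the trace of Frobenius of $\widetilde E$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:seven}
If $p>163$ and $7$ ramifies in $K$, then $\Q(P)=K$ and $j(P)$ is integral at the prime above $7$.
\end{lemma}

\begin{proof}
The first assertion is Mazur's theorem. The second is Kamienny's argument \cite[\S3]{Kamienny}. Suppose that $P$ reduces to a cusp. After applying $w$, both $P$ and $P^\sigma$ reduce to $\infty$. The image of $P+P^\sigma-2\infty$ in the Eisenstein quotient of $J_0(p)$ is a rational torsion point reducing to $0$ modulo $7$, so it is $0$. For $p>71$, the map from the symmetric square of $X_0(p)$ to this quotient is a formal immersion at $2\infty$ in characteristic $7$ \cite[Proposition~3.2]{Kamienny}. Hence $P=\infty$, a contradiction.
\end{proof}

\subsection{A reciprocity obstruction}
Local obstructions at ramified primes were studied by Ozman \cite{Ozman} for points with $P^\sigma=wP$, and they underlie the density results of \cite{KS,MT}. Condition (F3) allows us to use such an obstruction at every ramified prime simultaneously.

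\begin{proposition}\label{prop:dichotomy}
Let $K\in\cF$ have discriminant $D$. Suppose that $p>|D|^{1/2}$ and that $p$ exceeds a suitable absolute constant. Then one of the following holds.
\begin{enumerate}
\item[(S)] The prime $p$ splits in $K$, one has $P^\sigma\neq wP$, and for some $\fp\mid p$ one has $\lambda^{12}(\alpha\OO_K)\equiv\alpha^{12}\pmod\fp$ for all $\alpha$ prime to $p$.
\item[(I)] The prime $p$ is inert in $K$ and $p\equiv3\pmod4$. Moreover, $\lambda^{12}(\alpha\OO_K)\equiv\Nm(\alpha)^6\pmod p$ for all $\alpha$ prime to $p$, and $j(P)$ is integral at $2$, $3$ and $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (F3), every prime $q\mid D$ satisfies $q^{12}<p$. In particular, $p$ is unramified. Put $s=r+r'$, so that $\lambda^{12}(q\OO_K)=q^s$ for every prime $q\neq p$.

By Lemmas~\ref{lem:char} and~\ref{lem:seven}, the polynomials $x^2-ax+7$ and $x^{24}-7^s$ have a common root modulo $p$ for some integer $|a|\leq5$. The complex roots of the first have absolute value $\sqrt7$. So if $s\neq12$, their resultant is a nonzero integer of bounded size. As $p$ is large, $s=12$.

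Let $q\mid D$ and $q\OO_K=\fq^2$. Then $\beta^{24}=q^{12}$ in the notation of Lemma~\ref{lem:char}(2). Since $q^{12}\not\equiv1\pmod p$, the reduction at $\fq$ is potentially good. Moreover, $\zeta=\beta^2/q$ satisfies $\zeta^{12}=1$, and $a^2\equiv q(2+\zeta+\zeta^{-1})\pmod p$. Hence $p$ divides one of the integers
\[
a^2-kq\quad(0\leq k\leq4),\qquad (a^2-2q)^2-3q^2.
\]
They have absolute value at most $3q^2<p$, and the last is nonzero. Therefore $a=0$, or $q=3$ and $a=\pm3$. As $x^2-ax+q$ has a root in $\FF_p$, we obtain
\begin{equation}\label{eq:ramified}
\leg{-q}{p}=1\qquad\text{for every prime }q\mid D.
\end{equation}

Taking $q=3$ gives $p\equiv1\pmod3$, so $\{r,r'\}=\{0,12\}$ or $r=r'=6$. By (F2), we have $D=-\prod_{q\mid D}(-q)$. Thus \eqref{eq:ramified} gives
\[
\leg Dp=\leg{-1}p.
\]

If $p\equiv3\pmod4$, then $p$ is inert and $r=r'=6$. In particular, the reduction at $p$ is potentially good. We have already seen this at $3$. It also holds at the inert prime $2$, because $\lambda^{12}(2\OO_K)=2^{12}$ is neither $1$ nor $4^{12}$. This is case (I).

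If $p\equiv1\pmod4$, then $p$ splits and $\{r,r'\}=\{0,12\}$. Suppose that $P^\sigma=wP$. Then the reduction $(\widetilde E,\widetilde C)$ of $P$ at the ramified prime above $13$ is fixed by $w$. The curve $\widetilde E/\FF_{13}$ is supersingular, its Frobenius satisfies $\pi^2=-13$, and its automorphism group is $\{\pm1\}$ because $13\equiv1\pmod{12}$. So there is a geometric endomorphism $\phi$ with kernel $\widetilde C$ and $\phi^2=\pm p$. The sign is negative since the endomorphism algebra is definite.

The conjugate $\pi\phi\pi^{-1}$ has the same kernel, so it equals $\pm\phi$. As $\sqrt{-p}\notin\Q(\sqrt{-13})$, it equals $-\phi$. The endomorphism algebra is therefore the quaternion algebra $(-p,-13)$. This is ramified at $13$, so $\leg{-p}{13}=-1$. But quadratic reciprocity and \eqref{eq:ramified} give $\leg{-p}{13}=\leg{-13}p=1$. Hence $P^\sigma\neq wP$, and we are in case (S).
\end{proof}

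\subsection{Inert primes}
Write $h$ for the class number of $K$, and $h'$ for its odd part. Quotients of rank $0$ over an imaginary quadratic field were used in a similar way by Mazur \cite{Maz78} and Ellenberg \cite{Ellenberg}.

\begin{lemma}\label{lem:inert}
In case \textup{(I)}, suppose that $p>6h'+1$. Then $j(P)\in\OO_K$, and $u(P)=\pm p^k$ for some $0\leq k\leq12$.
\end{lemma}

\begin{proof}
Let $e_i$ be the supersingular points in characteristic $p$, and let $2w_i$ be the orders of their automorphism groups, so that $\sum1/w_i=(p-1)/12$. The $h$ curves with CM by $\OO_K$ reduce to a divisor $c=\sum r_ie_i$ of degree $h$. Gross's formula states that, for a newform $f$ of weight $2$ and level $p$, the $f$-component of $c$ is nonzero if and only if
\begin{equation}\label{eq:L}
L(f,1)L(f\otimes\chi_D,1)\neq0;
\end{equation}
see \cite[\S11]{Gross}, and \cite[Theorem~1.2]{CST} for composite $D$.

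If all these components vanish, then $c=k\sum e_i/w_i$, where $k=r_iw_i$ is an integer. Then $p-1$ divides $12h$. As $(p-1)/2$ is odd, it divides $3h'$, contrary to our assumption. So some $f$ satisfies \eqref{eq:L}. By \cite{KL} and \cite[Corollary~14.3]{Kato}, the corresponding quotient $A_f$ of $J_0(p)$ has $A_f(K)$ finite.

Suppose that $P$ reduces to a cusp at a prime above $q$. By (I), $q\geq5$ and $q\neq p$. After applying $w$, the cusp is $\infty$. Let $t\neq0$ be the Tate parameter of $P$, so that $v_q(t)\geq1/2$. Since $A_f(K)$ is finite,
\[
0=\int_\infty^P\omega_f=\sum_{n\geq1}\frac{a_n(f)}nt^n.
\]
The first term has smaller valuation than all the others, a contradiction. Hence $j(P)\in\OO_K$. Both $u$ and $p^{12}/u$ are integral over $\Z[j]$, so $u(P)$ divides $p^{12}$ in $\OO_K$. The result follows because $p$ is inert and $\OO_K^\times=\{\pm1\}$.
\end{proof}

\section{Rational points on \texorpdfstring{$X_0^+(p)$}{X0+(p)}}\label{sec:plus}

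Balakrishnan and Dogra \cite{BalDog} bound the zeros of a quadratic Chabauty function using a differential operator whose order grows with the genus. We choose a N\'eron--Severi class with $\ell$-adic coefficients for which an operator of bounded order suffices. Throughout this section, $\ell>e^{27}$ is a fixed prime and $|\ell|=1/\ell$.

\subsection{Zeros of double integrals}
For a nonzero meromorphic function $f$ on the $\ell$-adic open unit disc, let $Z(f,\rho)$ be its number of zeros in $|t|\leq\rho$, counted with multiplicity.

\begin{lemma}\label{lem:rolle}
If $f$ is nonconstant and $0<\rho<e^{-3}$, then
\[
Z(f,\rho)\leq Z(1/f,e^3\rho)+2Z(f',e^3\rho)+1.
\]
\end{lemma}

\begin{proof}
Put $N=Z(f',e^3\rho)$ and suppose that the inequality fails. For $\log\rho<s<\log\rho+3$, let $|\cdot|_s$ be the Gauss norm of radius $e^s$. The function $\log|f|_s$ is continuous and piecewise linear. Its slope $n=n(s)$ is the number of zeros minus the number of poles in $|t|\leq e^s$, so $n\geq2N+2$. Similarly, $\log|tf'|_s$ has slope at most $N+1$.

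Away from the break points, the term of degree $n$ dominates the Laurent expansion of $f$. Hence $\delta(s)=\log|f|_s-\log|tf'|_s$ satisfies
\[
0\leq\delta\leq-\log|n|\leq\log n,\qquad \delta'\geq n-N-1\geq n/2\geq e^\delta/2.
\]
Thus $e^{-\delta}$ takes values in $(0,1]$ and has derivative at most $-1/2$ on an interval of length $3$. This is impossible.
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $Y/\Q_\ell$ be a smooth projective curve of genus $g\geq2$ with good reduction, and let $\theta:Y(\Qbar_\ell)\to\Qbar_\ell$ be analytic on each residue disc. Let $0\leq r\leq8$. Suppose that there are linearly independent holomorphic differentials $\omega_1,\dots,\omega_r$, differentials of the second kind $\eta_1,\dots,\eta_r$ with linearly independent cohomology classes, and a rational differential $\xi$, such that on each residue disc
\[
d\theta=\xi+\sum_{i=1}^rF_i\omega_i,\qquad dF_i=\eta_i.
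\]
If $r=0$, suppose that $\xi\neq0$. Then $\theta$ takes any given value at $O_\ell(g)$ points of $Y(\Q_\ell)$.
\end{lemma}

\begin{proof}
Consider the Wronskians $W_0=1$, $W_k=\Wr(\omega_1,\dots,\omega_k)$ for $1\leq k\leq r$, and $W_{r+1}=\Wr(\omega_1,\dots,\omega_r,d\theta)$. In the last determinant, subtracting $F_i$ times the $i$th column from the last column, for each $i$, removes every occurrence of the $F_i$. So $W_{r+1}$ is algebraic and independent of the disc. It has no poles because $\theta$ is analytic.

By Ostrowski's theorem, primitives of cohomologically independent differentials are algebraically independent over the function field. So $\omega_1,\dots,\omega_r,d\theta$ are linearly independent on each disc. Hence each $W_k$ is a nonzero holomorphic section of $(\Omega^1)^{\otimes k(k+1)/2}$, and the $W_k$ have $O(g)$ zeros in total.

Fix a value $c$ and a residue disc, with parameter $t$. Put $f_0=\theta-c$ and
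\[
f_k=\Wr(\omega_1,\dots,\omega_{k-1},d\theta)/W_k\qquad(1\leq k\leq r+1).
\]
Then $f_{r+1}=1$. With Wronskians taken with respect to $t$, the usual identities give
\[
f_0'=f_1W_1,\qquad f_k'=f_{k+1}W_{k-1}W_{k+1}/W_k^2\quad(1\leq k\leq r).
\]
Apply Lemma~\ref{lem:rolle} to $f_k$ with $\rho=e^{3k}/\ell$, for $0\leq k\leq r$. We obtain $Z(f_0,1/\ell)\ll1+m$, where $m$ is the number of zeros of $W_1\cdots W_{r+1}$ in the disc. The $\Q_\ell$-points of the disc satisfy $|t|\leq1/\ell$, and $\#Y(\FF_\ell)\ll_\ell g$ by the Weil bound. Summing over the discs proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plus}}
Let $p>\ell$, and let $Y=X_0^+(p)$. Its genus satisfies $2\leq g\ll p$. Embed $Y$ in its Jacobian $J$ using the cusp. We use the following results, in which $H^1$ denotes de Rham cohomology and $\Omega^1$ the space of holomorphic differentials.

\begin{enumerate}
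\item[(a)] (Dogra--Le Fourn \cite[\S1.1]{DLF}.) There is an isogeny $J\to A\times B$ with $\operatorname{Hom}(A,B)=0$ and $\operatorname{rank}A(\Q)=\dim A\geq2$ with the following property. Let $\iota:Y\to A$ be the induced map. If $L$ is a symmetric line bundle on $A$ with $\deg\iota^*L=0$, then the class of $\iota^*L$ has torsion image in $B$.
\item[(b)] The curve $Y$ has good reduction away from $p$, and it has a regular semistable model over $\Z_p$ with irreducible special fibre \cite[Lemma~5.2]{BDMTV}.
\item[(c)] (Besser--M\"uller--Srinivasan \cite[\S\S3--7]{BMS}.) The Poincar\'e bundle $\cP$ on $A\times A^\vee$ carries an $\ell$-adic log function whose curvature
\[
\alpha\in\bigl(H^1(A)\otimes\Omega^1(A^\vee)\bigr)\oplus\bigl(H^1(A^\vee)\otimes\Omega^1(A)\bigr)
\]
has cup product $c_1(\cP)$. Together with the canonical valuations at the other primes, it defines a bilinear height pairing on $A(\Q)\times A^\vee(\Q)$. Suppose that a map $Y\to A\times A^\vee$ pulls $\cP$ back to the trivial bundle. Then the valuations of a trivialising section factor through the reduction graphs of $Y$. Its logarithm is a Coleman function, analytic on each residue disc, with differential $\xi+\sum(\int\eta_i)\omega_i$. Here $\sum[\eta_i]\otimes\omega_i$ is any expression for the pullback of $\alpha$, and $\xi$ is a rational differential.
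\end{enumerate}

Suppose first that the logarithm $A(\Q)\otimes\Q_\ell\to\operatorname{Lie}(A_{\Q_\ell})$ is not surjective. Then the integral of some nonzero holomorphic differential vanishes on $Y(\Q)$, and Lemma~\ref{lem:zeros} with $r=0$ gives the result.

We may therefore assume that this logarithm is an isomorphism, and then the same holds for $A^\vee$. The height pairing in (c) is thus a bilinear form in the logarithms of $A$ and $A^\vee$. Subtract this form from the log function. The new curvature, which we still call $\alpha$, lies in the same space and has the same cup product, and the new height pairing is zero.

The variety $A$ is isogenous to a product of distinct newform quotients. So a polarisation identifies $\NS(A)\otimes\Q$ with $\End(A)\otimes\Q$, which is a product of totally real fields of total degree $\dim A$, and $H^1(A)$ is free of rank $2$ over this algebra. Choose symmetric bundles $L_k$ whose classes form a basis of the hyperplane $\deg\iota^*L=0$, and let $\lambda_k:A\to A^\vee$ be the associated homomorphisms.

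The image of $\iota^*:A^\vee\to J$ is the identity component of $\ker(J\to B)$. So by (a), after replacing $L_k$ by a power, there is $c_k\in A^\vee(\Q)$ such that $(\iota,\lambda_k\iota+c_k)^*\cP$ is trivial. Let $\theta_k$ be the logarithm of a trivialising section. By (b), the valuations of this section are constant on $Y(\Q)$. The height pairing is zero, so $\theta_k$ is constant on $Y(\Q)$.

Each primitive idempotent of $\End(A)\otimes\Qbar_\ell$ has rank $2$ on $H^1(A)$. Some nonzero linear combination of two of them lies in the above hyperplane. Write it as $\sum\gamma_k[L_k]$ with $\gamma_k\in\Qbar_\ell$, and put
\[
\theta=\sum_k\gamma_k\theta_k,\qquad \Lambda=\sum_k\gamma_k\lambda_k^*:H^1(A^\vee)\to H^1(A).
\]
Then $\Lambda$ has rank at most $4$. Every term of $\alpha$ has exactly one tensor factor coming from $A^\vee$. Hence the curvature of $\theta$ is obtained from $\alpha$ by applying $\Lambda$ to that factor and then pulling back by $\iota$. This tensor has rank at most $8$. It is nonzero, because $\iota^*$ is injective on $H^1(A)$ and the cup product on $A$ is $2\sum\gamma_kc_1(L_k)\neq0$.

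Writing the tensor with the least possible number of terms, we see that $\theta$ satisfies the hypotheses of Lemma~\ref{lem:zeros}. Since $\theta$ is constant on $Y(\Q)$ and $\ell$ is fixed, $\#Y(\Q)\ll g\ll p$.\qed

\section{Exceptional quadratic points}\label{sec:exc}

Let $V_p\subseteq S_2(\Gamma_0(p))$ be the span of the newforms $f$ with $L(f,1)\neq0$. We view its elements as differentials on $X_0(p)$; they satisfy $w^*\omega=-\omega$. They are the differentials coming from the winding quotient of $J_0(p)$, which has finitely many rational points \cite{KL,Merel}. Parent \cite{Parent} used this quotient to bound the heights of quadratic points with $P^\sigma\neq wP$, assuming a conjecture of Brumer.

We count these points by symmetric Chabauty, as in \cite{Siksek}. To obtain a bound independent of $p$, we use elements of $V_p$ that are restrictions of modular forms on a fixed surface.

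\subsection{Maps of bounded degree}
The commutation argument below is modelled on that of Kenku and Momose \cite{KM} for automorphisms.

\begin{lemma}\label{lem:maps}
Fix $m$. If $p$ is sufficiently large, then every morphism of smooth projective complex curves $f:X_0(p)\to Z$ with $1\leq\deg f\leq m$ and $f\circ w=f$ has degree $2$.
\end{lemma}

\begin{proof}
The gonality of $X_0(p)$ tends to infinity with $p$ \cite{Abramovich}, so we may assume that it exceeds $6m$. In particular, $Z$ has positive genus. Let $\Gamma=f^*f_*$, acting on divisors. The geometric endomorphism algebra of $J_0(p)$ is the Hecke algebra \cite{Ribet}, so $\Gamma$ commutes with all Hecke operators on $J_0(p)$.

For any points $x,y$, the divisor $(\Gamma T_2-T_2\Gamma)(x-y)$ is therefore principal. Its polar part has degree at most $6m$, so it is zero. Thus $(\Gamma T_2-T_2\Gamma)(x)$ is independent of $x$. A given point lies in its support for only finitely many $x$, so this divisor is zero.

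It follows that $T_2\Gamma(\infty)=3\Gamma(\infty)$. A finite set of points that is stable under $T_2$ consists of cusps, so the fibre of $f$ through $\infty$ is supported on $\{\infty,0\}$. The space $f^*\Omega^1(Z)$ is the image of $\Gamma$ on differentials. It is nonzero and Hecke-stable, so it contains a newform, whose differential does not vanish at $\infty$. Hence $f$ is unramified at $\infty$, and also at $0=w\infty$. So $\deg f=2$.
\end{proof}

\subsection{Cusp forms from a fixed surface}
Put $n=13\cdot17$, and let $Y=\Gamma(n)\backslash\mathbb H$. That products of weight one Eisenstein series detect nonvanishing central values is well known; see \cite[Chapter~IV]{GZ} and \cite{BG}.

\begin{proposition}\label{prop:forms}
For all sufficiently large $p$, there are
\[
H_1,\dots,H_4\in M_1(\Gamma(n))\otimes M_1(\Gamma(n)),
\]
with algebraic Fourier coefficients and depending only on $p\bmod n$, such that the differentials $\omega_i=H_i(\tau,p\tau)\,2\pi i\,d\tau$ are nonzero elements of $V_p$ and
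\[
\C(\omega_1/\omega_2,\ \omega_3/\omega_4)=\C(X_0^+(p)).
\]
\end{proposition}

\begin{proof}
Let $l\in\{13,17\}$, and let $\chi$ be an odd character modulo $l$. Consider the Eisenstein series
\[
E_\chi(\tau)=\tfrac12L(0,\chi)+\sum_{m\geq1}\sum_{k\mid m}\chi(k)e^{2\pi im\tau}\in M_1(\Gamma_0(l),\chi).
\]
For $\gamma\in\Gamma_0(p)$, put $\gamma'=\delta\gamma\delta^{-1}$, where $\delta=\operatorname{diag}(p,1)$. Define
\[
H_\chi(\tau,\tau')=\sum_{\gamma\in\Gamma_0(lp)\backslash\Gamma_0(p)}(E_\chi|_1\gamma)(\tau)\,(E_{\bar\chi}|_1\gamma')(\tau').
\]
Since $\Gamma_0(p)$ surjects onto $\SL_2(\FF_l)$, this form depends only on $\chi$ and $p\bmod l$. It is invariant under all pairs $(\gamma,\gamma')$. Its restriction $G_\chi(\tau)=H_\chi(\tau,p\tau)$ is the trace of $E_\chi(\tau)E_{\bar\chi}(p\tau)$ to $M_2(\Gamma_0(p))$.

\emph{Step 1: $G_\chi$ is orthogonal to every newform $f$ with $L(f,1)=0$.} The weight one Eisenstein series of level $lp$ and character $\bar\chi$ attached to the cusp $\infty$ is a nonzero multiple of $E_{\bar\chi}(p\tau)-cE_{\bar\chi}(\tau)$ for some constant $c$. By the Rankin--Selberg method \cite{Shimura}, the Petersson product of $f$ with $E_\chi$ times this series is a multiple of $L(f,1)$, the cofactor being a twisted central value. The remaining form $E_\chi(\tau)E_{\bar\chi}(\tau)$ has level $l$. So its trace has weight $2$ and level $1$, and is zero.

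\emph{Step 2: choice of the forms.} Let $S,T$ be the standard generators of $\SL_2(\Z)$. Modulo $l$, the cosets are represented by $1$ and $ST^k$, for $0\leq k<l$. The constant term of $E_{\bar\chi}|_1(ST^k)'$ is independent of $k$. Also, $E_\chi|_1S$ is a multiple of $E_{\bar\chi}(\tau/l)$, and $U_lE_{\bar\chi}=E_{\bar\chi}$. Hence
\[
H_\chi(\tau,i\infty)=\tfrac12L(0,\bar\chi)E_\chi(\tau)+c'E_{\bar\chi}(\tau)
\]
for some constant $c'$, and $L(0,\bar\chi)\neq0$.

There are at least three conjugate pairs of nonreal odd characters modulo $l$. Taking one character from each pair gives forms $H_\chi$ whose values at $\tau'=i\infty$ are linearly independent. A combination $H$ of them restricts to a cusp form exactly when $H(i\infty,i\infty)=0$, which is one linear condition. By Step~1, this cusp form lies in $V_p$. Choose two independent such combinations $H_1,H_2$ for $l=13$, and $H_3,H_4$ for $l=17$. Then $R_{13}=H_1/H_2$ and $R_{17}=H_3/H_4$ are nonconstant along $\tau'=i\infty$.

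\emph{Step 3: $R_{13}$ and $R_{17}$ are algebraically independent.} Suppose not. Since $R_{13}(\tau,i\infty)$ is nonconstant, the implicit function theorem shows that $R_{17}$ is a holomorphic function of $R_{13}$ near $(\tau_0,i\infty)$, for general $\tau_0$. So $R_{17}$ has period $13$ in $\tau'$. It also has period $17$, and hence period $1$.

The stabiliser of $R_{17}$ in $\SL_2(\FF_{17})^2$ thus contains $(1,T)$ and all pairs $(\gamma,\gamma')$. As the conjugates of $T$ generate $\SL_2(\FF_{17})$, the stabiliser is the whole group. So $R_{17}(\tau,i\infty)$ is a nonconstant rational function of $j$, and its degree on $X(17)$ is at least $\deg j$. But a ratio of two forms of weight one has degree at most $(\deg j)/12$, a contradiction.

\emph{Step 4: conclusion.} By Step~3, there is a dense open subset of $Y\times Y$ on which the $H_i$ do not vanish and $(R_{13},R_{17})$ has finite fibres of bounded size. The map $\tau\mapsto(\tau,p\tau)$ sends
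\[
Y_p=(\Gamma(n)\cap\Gamma_0(p))\backslash\mathbb H
\]
birationally onto a curve in $Y\times Y$. These curves are distinct for distinct $p$, so they meet the open subset when $p$ is large. As there are finitely many classes $p\bmod n$, the subfield $\C(\omega_1/\omega_2,\omega_3/\omega_4)$ has bounded index in $\C(X_0(p))$. It is fixed by $w$, so Lemma~\ref{lem:maps} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exc}}
We use the uniform finiteness theorem for $7$-adic subanalytic sets of Denef and van den Dries \cite[\S3]{DvdD}, in the following form. Let $B$ and $M$ be compact $7$-adic analytic manifolds, and let $S\subseteq B\times M$ be defined by the vanishing of finitely many locally analytic functions. Then the number of isolated points of the fibre $S_b$ is bounded independently of $b\in B$. Functions and variables over finite extensions of $\Q_7$ are covered by restriction of scalars.

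Fix an embedding $\Qbar\hookrightarrow\Qbar_7$. We may also fix the class of $p$ modulo $n$. All choices and implied constants below are then independent of $p$.

\emph{Step 1: residue discs.} By Lemmas~\ref{lem:char}(2) and~\ref{lem:seven}, each $P\in\Sigma_p$ reduces to a pair $(\widetilde E,\widetilde C)$ over $\FF_7$. There are boundedly many such $\widetilde E$. As $p\nmid a^2-28$, each has at most two Frobenius-stable subgroups of order $p$. So the points of $\Sigma_p$ have $O(1)$ reductions.

The map $Y_p\to Y_0(p)$ has bounded degree. Hence there is a fixed finite extension $F/\Q_7(\zeta_n)$ such that every $P\in\Sigma_p$ lifts to $Y_p(\OO_F)$. We choose such lifts. They lie in $O(1)$ residue discs of $Y_p$.

\emph{Step 2: a fixed analytic family.} On each of the finitely many residue discs that meet $Y(\OO_F)$, choose an algebraic function as parameter. The two maps $Y_p\to Y$ given by $\tau$ and $p\tau$ are finite \'etale over $\OO_F$. They identify a residue disc $U$ of $Y_p$ with residue discs of $Y$, with parameters $t$ and $t'$ say. So on $U$ we have $t'=\varphi(t)$, where $\varphi\in\OO_F[[t]]$ and $\varphi'$ is a unit.

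The Schwarzian derivatives $S_1=\{\tau,t\}$ and $S_2=\{\tau,t'\}$ are algebraic functions on $Y$ without poles in the respective discs. Since $\tau\mapsto p\tau$ is a M\"obius transformation,
\[
\{\varphi,t\}=S_1(t)-S_2(\varphi)\varphi'^2.
\]
This differential equation of order three does not involve $p$. For $t_0\in\mathfrak m_F$, the initial data
\[
b=(t_0,\varphi(t_0),\varphi'(t_0),\varphi''(t_0))
\]
lie in the compact set $B_0=\mathfrak m_F\times\mathfrak m_F\times\OO_F^\times\times\OO_F$. Solutions of an analytic differential equation depend analytically on their initial data. So by compactness there are $\varepsilon>0$ and a function $\Phi(b,x)$, locally analytic in $b\in B_0$ and given by a convergent power series on $|x|\leq\varepsilon$, such that $\varphi(t_0+x)=\Phi(b,x)$.

The square of the Hodge bundle of $Y$ is the bundle of differentials. Since $7$ is odd, over a fixed finite extension $F'/F$ the Hodge bundle has generators $\sqrt{dt}$ and $\sqrt{dt'}$ on the two discs. We take $F'$ to contain the coefficients of the $H_i$ and the square roots of the units of $F$. Write $H_i=h_i(t,t')\sqrt{dt}\sqrt{dt'}$. As $d(p\tau)=p\,d\tau$, on $U$ we have
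\[
\omega_i=h_i(t,\varphi(t))\,\bigl(\varphi'(t)/p\bigr)^{1/2}\,dt.
\]
After shrinking $\varepsilon$, it follows that for $|x|\leq\varepsilon$,
\begin{equation}\label{eq:family}
\int_{t_0}^{t_0+x}\omega_i=\kappa\, I_i(b,x),\qquad \kappa=(\varphi'(t_0)/p)^{1/2}\in\OO_{F'}^\times,
\end{equation}
where the analytic functions $I_i$ depend only on the two discs of $Y$.

Similarly, write the weight $12$ form $\eta^{24}$ as $\Delta_1(t)\,dt^6$ and $\Delta_2(t')\,dt'^6$. Then $u=p^6\Delta_1(t)/(\Delta_2(\varphi)\varphi'^6)$ on $U$. So
\begin{equation}\label{eq:unit}
u(t_0+x)=u(t_0)\,I_0(b,x)
\end{equation}
for another fixed analytic function $I_0$.

\emph{Step 3: assertion \textup{(2)}.} By Step~1, the chosen lifts lie in $O(1)$ discs of radius $\varepsilon$. If such a disc contains a point with $u=c$, take that point as $t_0$. By \eqref{eq:unit}, the other such points satisfy $I_0(b,x)=1$. These solutions are isolated because $u$ is nonconstant, so there are $O(1)$ of them.

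\emph{Step 4: assertion \textup{(1)}.} Let $P\in\Sigma_p$, put $Q=wP^\sigma\in\Sigma_p$, and suppose that $P\neq Q$. The rational divisor $P+P^\sigma-\infty-0$ has torsion image in the winding quotient. Since $w^*\omega_i=-\omega_i$, the $7$-adic abelian integrals satisfy
\[
\int_Q^P\omega_i=\int_\infty^P\omega_i+\int_0^{P^\sigma}\omega_i=0\qquad(1\leq i\leq4).
\]
The lifts of the pairs $(P,Q)$ lie in $O(1)$ products of two discs of radius $\varepsilon$. In each product, take one pair $(P_0,Q_0)$ as the centre. Every other pair in it satisfies $\int_{P_0}^P\omega_i=\int_{Q_0}^Q\omega_i$. By \eqref{eq:family}, its coordinates $(x,y)$ solve a system
\begin{equation}\label{eq:system}
\kappa\,I_i(b,x)=\kappa^*I_i^*(b^*,y)\qquad(1\leq i\leq4),
\end{equation}
where the stars refer to the disc of $Q_0$. The parameters $(b,b^*,\kappa,\kappa^*)$ lie in a fixed compact manifold. So it suffices to show that $(P,Q)$ is an isolated solution.

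If it is not, there is a nonconstant formal arc $(P(s),Q(s))$ through $(P,Q)$ on which \eqref{eq:system} holds. Each $\omega_i$ has the same pullback along $P(s)$ and $Q(s)$, so both components are nonconstant. By Proposition~\ref{prop:forms}, they have the same image in $X_0^+(p)$. Thus $Q(s)=P(s)$ or $Q(s)=wP(s)$ on $X_0(p)$. The first case gives $Q=P$. In the second, $w^*\omega_1=-\omega_1$ forces the pullback of $\omega_1$ to vanish. Both are impossible.\qed

\section{Counting the exceptional fields}\label{sec:count}

Let $\cF(X)$ be the set of fields in $\cF$ with $X/2<|D|\leq X$, where $X$ is large. We bound the number of these fields that admit a new isogeny, treating large primes and fixed levels separately.

\subsection{Class numbers and character sums}
Call $K\in\cF(X)$ \emph{typical} if
\begin{equation}\label{eq:typical}
h\leq\sqrt X(\log X)^{1/100}\qquad\text{and}\qquad h'\leq\sqrt X(\log X)^{-3/5}.
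\end{equation}
For $\sqrt X\leq z\leq X$, call a fundamental discriminant $d$ \emph{$z$-biased} if
\[
\Bigl|\sum_{q\leq z}\chi_d(q)\Bigr|>\frac{\pi(z)}{10},
\]
where the sum is over primes.

\begin{lemma}\label{lem:typical}
All but $o(X)$ fields in $\cF(X)$ are typical. For a fixed integer $A\geq1$, there are $O_A((\log X)^{4A})$ discriminants with $|d|\leq X^A$ that are $z$-biased.
\end{lemma}

\begin{proof}
The class numbers of the imaginary quadratic fields with $|D|\leq X$ have sum $O(X^{3/2})$. So the first bound in \eqref{eq:typical} fails for $o(X)$ fields. By the Hardy--Ramanujan theorem, all but $o(X)$ discriminants have $\nu\geq0.9\log\log X$ prime factors. Genus theory gives $h'\leq h/2^{\nu-1}$, and the second bound follows since $0.9\log2>0.62$.

Put $k=4A$, so that $z^k\geq X^{2A}$. The large sieve for primitive Dirichlet characters gives
\[
\sum_{|d|\leq X^A}\Bigl|\sum_{q\leq z}\chi_d(q)\Bigr|^{2k}\ll z^k\,k!\,\pi(z)^k.
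\]
Hence the number of biased $d$ is $\ll_A(z/\pi(z))^k\ll_A(\log X)^k$.
\end{proof}

\subsection{Large split primes}

\begin{proposition}\label{prop:split}
The number of $K\in\cF(X)$ for which case \textup{(S)} of Proposition~\ref{prop:dichotomy} occurs with some $p>\sqrt X$ is $o(X)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:exc}(1), the primes $p\leq X^{3/4}$ account for $O(X^{3/4})$ fields. Put $z=\sqrt X(\log X)^2$. By Lemma~\ref{lem:typical}, it suffices to rule out $p>X^{3/4}$ when $K$ is typical and $D$ is not $z$-biased.

Such a field has $\gg\sqrt X\log X$ split prime ideals of norm at most $z$. Those in a given ideal class correspond to pairwise nonproportional lattice vectors in a disc, so there are $O(z/\sqrt X)=O((\log X)^2)$ of them. Call a class \emph{rich} if it contains at least $37$. By \eqref{eq:typical}, there are $\gg\sqrt X/\log X$ rich classes.

Let $c$ be a rich class, and choose an integral ideal $\fa\in c^{-1}$ prime to $p$. For each of these primes $\fq\in c$, of norm $q$, write $\fa\fq=\alpha\OO_K$ and take $\beta$ as in Lemma~\ref{lem:char}(2). We work in $\OO_K/\fp=\FF_p$. By (S), the element $\kappa=\beta/\alpha$ satisfies $\kappa^{12}=\lambda^{12}(\fa)^{-1}$, so it takes at most $12$ values. Moreover,
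\[
\beta\equiv\kappa\alpha,\qquad q/\beta\equiv\bar\alpha/(\kappa\Nm\fa)\pmod\fp.
\]
There are three types of reduction: potentially multiplicative with $\beta=1$, potentially multiplicative with $\beta=q$, and potentially good. So two of the primes, $\fq_1\neq\fq_2$, have the same $\kappa$ and the same type.

In the two multiplicative cases, $\fp$ divides $\alpha_1-\alpha_2$ or its conjugate. Then $p$ divides the positive integer $\Nm(\alpha_1-\alpha_2)/\Nm\fa\leq4z$, which is impossible. So the reduction is potentially good, and the traces satisfy
\[
a_i\equiv\kappa\alpha_i+\bar\alpha_i/(\kappa\Nm\fa)\pmod\fp.
\]

Write $\alpha_1\bar\alpha_2-\bar\alpha_1\alpha_2=m\sqrt D\,\Nm\fa$. Then $m$ is an integer with $0<|m|\leq2z/\sqrt{|D|}$. The element $\gamma=a_2\alpha_1-a_1\alpha_2\in\fa$ satisfies
\[
\gamma\equiv m\sqrt D/\kappa,\qquad \bar\gamma\equiv-\kappa m\sqrt D\,\Nm\fa\pmod\fp.
\]
In particular $\gamma\neq0$. So $\gamma\fa^{-1}$ is an integral ideal in the class $c$, and its norm $N$ satisfies
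\[
N\leq16z^2,\qquad N\equiv-m^2D\pmod p.
\]

By the divisor bound, the number of ideals with these properties, for all possible $m$ together, is
\[
\ll_\varepsilon X^\varepsilon(z^2/p+1)\ll X^{1/4+2\varepsilon}.
\]
This is less than the number of rich classes, a contradiction.
\end{proof}

\subsection{Large inert primes}
We use two results on small primes. First, there is an absolute constant $L$ such that, for large $|D|$, every ideal class of $K$ contains at least seven prime ideals of degree one and norm at most $|D|^L$. This follows from the Linnik-type lower bounds of \cite{Weiss,TZ}. Second, the least prime that splits completely in a biquadratic field of discriminant $d$ is $O_\varepsilon(|d|^{1/4+\varepsilon})$ \cite{Pollack}.

\begin{proposition}\label{prop:inert}
The number of $K\in\cF(X)$ for which case \textup{(I)} of Proposition~\ref{prop:dichotomy} occurs with some $p>\sqrt X$ is $o(X)$.
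\end{proposition}

\begin{proof}
We may restrict to typical $K$. Then $p>6h'+1$, so Lemma~\ref{lem:inert} applies. By Theorem~\ref{thm:exc}(2),
\begin{equation}\label{eq:perprime}
\text{each prime $p>\sqrt X$ accounts for $O(1)$ typical fields.}
\end{equation}

By (I), $\psi(\fa)=\lambda^{12}(\fa)\Nm\fa^{-6}$ is a character of the class group. Its values are squares in $\FF_p^\times$. Since $p\equiv3\pmod4$, it has odd order, and so $\psi^{h'}=1$.

Let $q$ be a split prime, so $q\geq5$ by (F1), and choose $\fq\mid q$. The reduction at $\fq$ is potentially good. With $\beta$ and $a$ as in Lemma~\ref{lem:char}(2), put $\mu=\beta^2/q$. Then
\[
\mu^6=\psi(\fq),\qquad a^2\equiv q(2+\mu+\mu^{-1})\pmod p.
\]
We make two observations.
\begin{enumerate}
\item[(i)] If $q$ also splits in $\Q(\sqrt{-p})$, then $\mu$ is a square in $\FF_p^\times$. So $\mu$ has odd order, $\mu\neq-1$ and $\mu^{3h'}=1$.
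\item[(ii)] Distinct split primes $q_1,q_2<\sqrt p/2$ cannot have the same value $\mu\neq-1$. Otherwise $a_1^2q_2\equiv a_2^2q_1\not\equiv0\pmod p$. Both sides are less than $p$, so they are equal and $q_1\mid a_1$. This contradicts $0<|a_1|\leq2\sqrt{q_1}<q_1$.
\end{enumerate}

We first show that $p\leq X^A$ for an absolute constant $A$. Suppose that $\psi(c)\neq1$ for some class $c$. Then $c^2\neq1$, so seven prime ideals in $c$ are split and have distinct norms. Their values $\mu$ lie among the sixth roots of $\psi(c)$, and none is $-1$. By (ii), $p\leq4|D|^{2L}$.

Suppose instead that $\psi=1$; this is Momose's second type. Choose a prime $q\ll(p|D|)^{2/3}$ that splits completely in $K(\sqrt{-p})$. By (i), $\mu^3=1$, so $p$ divides $a^2-4q$ or $a^2-q$. These integers are nonzero, so $p\leq4q$. Hence $p\ll|D|^2$.

Now put $z=\sqrt X(\log X)^{9/20}$. By \eqref{eq:perprime}, the primes $p\leq4z^2$ account for
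\[
O(\pi(4z^2))=O\bigl(X(\log X)^{-1/10}\bigr)
\]
fields. Suppose that $4z^2<p\leq X^A$. By (i) and (ii), at most
\[
3h'\leq3\sqrt X(\log X)^{-12/20}
\]
primes $q\leq z$ split completely in $K(\sqrt{-p})$. If none of the fundamental discriminants $D$, $-p$ and $-pD$ is $z$-biased, there are at least
\[
\tfrac7{40}\pi(z)-O(\log X)\gg\sqrt X(\log X)^{-11/20}
\]
such primes. So one of the three is biased.

Each biased discriminant accounts for $O(1)$ fields. This is clear for $D$. It holds for $-pD$ because $p$ is its largest prime factor, and for $-p$ by \eqref{eq:perprime}. Lemma~\ref{lem:typical} completes the proof.
\end{proof}

\subsection{Fixed levels}\label{sec:small}

\begin{lemma}\label{lem:density}
For large $X$, the number of $K\in\cF$ with $|D|\leq X$ is $\gg X$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem, there is a finite set of squarefree positive integers $k$, prime to $2\cdot3\cdot5\cdot7\cdot13$, that realises each class in $(\Z/40\Z)^\times$ with each parity of the number of prime factors. Let $M$ be the product of these integers and $2\cdot3\cdot5\cdot7\cdot13$. For every squarefree $m>0$ prime to $M$, some $k$ in the set makes $D=-273km$ satisfy (F1) and (F2). Distinct $m$ give distinct $D$.

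By Dickman's theorem, $\gg x$ integers up to $x$ have no prime factor exceeding $x^{1/25}$. Write each as $mm'$, where $m$ is the product of the primes that divide it exactly once and do not divide $M$. The sum of $1/m'$ over all possible $m'$ converges, so $m'$ is bounded for $\gg x$ of these integers. This gives $\gg x$ values of $m$. For large $x$, those with $m\geq x^{24/25}$ give discriminants satisfying (F3), and $|D|\ll x$.
\end{proof}

\begin{lemma}\label{lem:fixed}
For each $N\notin\Isog(\Q)$, the number of $K\in\cF(X)$ with $N\in\Isog(K)$ is $o_N(X)$.
\end{lemma}

\begin{proof}
The curve $X_0(N)$ has positive genus, and its rational points are cusps. Suppose first that its genus is at least $2$. We may assume that it has infinitely many quadratic points. By \cite{Bars}, and since $N\neq37,43$, either $X_0(N)$ is hyperelliptic or
\[
N\in\{53,61,65,79,83,89,101,131\}.
\]
In these cases $X_0(N)(K)=X_0(N)(\Q)$ for $100\%$ of quadratic fields, by \cite[Corollary~5]{KS} and \cite[Corollary~1.6]{MT} respectively.

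Otherwise $N\in\{20,24,32,36,49\}$, and $E=X_0(N)$ is an elliptic curve of conductor $N$ and rank $0$. We claim that its twist $E^{(D)}$ has root number $+1$. Write $D=d_0d$, where $d_0$ is given below, and let $N_0$ be the conductor of $E^{(d_0)}$.
\[
\begin{array}{c|ccccc}
N&20&24&32&36&49\\ \hline
d_0&1&-3&1&-3&-7\\
N_0&20&72&32&36&49
\end{array}
\]
Every elliptic curve of one of these conductors $N_0$ has root number $+1$ \cite{Cremona}. As $d$ is prime to $N_0$, the root number of $E^{(D)}$ is $\chi_d(-N_0)$. For $N=20,32$ this is $+1$ because $\chi_D(-1)=\chi_D(2)=\chi_D(5)=-1$. For $N=36,49$ it is $+1$ because $d>0$. For $N=24$ it is $+1$ because $d>0$ and $d\equiv1\pmod8$.

Smith \cite[Theorem~1.1]{Smith} proves that $100\%$ of the quadratic twists of any elliptic curve over $\Q$ have $2^\infty$-Selmer corank at most $1$. The parity of this corank is given by the root number \cite{Monsky}. Hence $E(K)$ is finite for all but $o(X)$ fields $K\in\cF(X)$. By Northcott's theorem, $E$ has finitely many torsion points of degree $2$. So $E(K)=E(\Q)$ with $o(X)$ exceptions.
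\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The first assertion is Lemma~\ref{lem:density}. Fix $p_0\geq163^2$ such that Theorems~\ref{thm:plus} and~\ref{thm:exc} apply to all $p>p_0$.

Let $K\in\cF(X)$, and suppose that $\Isog(K)\neq\Isog(\Q)$. Since $\Isog(\Q)\subseteq\Isog(K)$, there is a least $N\in\Isog(K)\setminus\Isog(\Q)$. Its proper divisors lie in $\Isog(\Q)$. So either $N\leq p_0$, or $N=p$ is a prime greater than $p_0$. By Lemma~\ref{lem:fixed}, the first case occurs for $o(X)$ fields.

In the second case, choose $P\in Y_0(p)(K)$. By Lemma~\ref{lem:seven}, $P\in\Sigma_p$ and $K=\Q(P)$. If $P^\sigma=wP$, then $P$ lies above a rational point of $X_0^+(p)$, and this point determines $K$. So by Theorems~\ref{thm:plus} and~\ref{thm:exc}(1), each $p$ accounts for $O(p)$ fields. The primes $p_0<p\leq\sqrt X$ therefore account for
\[
\ll\sum_{p\leq\sqrt X}p\ll\frac X{\log X}
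\]
fields. By Propositions~\ref{prop:dichotomy}, \ref{prop:split} and~\ref{prop:inert}, the primes $p>\sqrt X$ account for $o(X)$ fields.

Summing over dyadic ranges, there are $o(X)$ fields $K\in\cF$ with $|D|\leq X$ and $\Isog(K)\neq\Isog(\Q)$. Together with Lemma~\ref{lem:density}, this proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.\qed

\begin{remark}
Smith's theorem is used only for the five composite levels of genus one in Lemma~\ref{lem:fixed}. Corollary~\ref{cor:main} concerns prime degrees, so it does not depend on that theorem.
\end{remark}

\end{document}
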